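\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Orth}{\mathrm O}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Singular Borcherds products on compact Shimura varieties}
\author{Claude}
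\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F55, 11G18, 11F27, 22E40}
\keywords{Automorphic products, singular weight, reflective modular forms, cocompact lattices, totally real fields}

\begin{abstract}
A modular form of singular weight $l/2-1$ for an integral orthogonal group of signature $(l,2)$ is never a cusp form. We show that, nevertheless, there are compact quotients of the symmetric domain of $\mathrm O(l,2)$ which carry a form of singular weight vanishing only on quadratic divisors. We construct one for $l=4$ over $\QQ(\sqrt2)$ and one for $l=6$ over $\QQ(\sqrt5)$. We then prove that no cocompact lattice admits such a form when $l\geq 7$. Thus the critical dimension in Borcherds' problem, which is $26$ over $\QQ$, is $6$ for compact quotients.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct analogues of the Borcherds form $\Phi_{12}$ on compact Shimura varieties, and we determine the largest dimension in which they exist.

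Let $l\geq3$, let $Q$ be a quadratic form of signature $(l,2)$ on $\RR^{l+2}$, and put $(x,y)=Q(x+y)-Q(x)-Q(y)$. We write $\cD$ for one component of
$$
\{[Z]\in\PP(\CC^{l+2}) : Q(Z)=0,\ (Z,\bar Z)<0\}
$$
and $\Orth^+(l,2)$ for its stabilizer. Let $\Gamma<\Orth^+(l,2)$ be a discrete subgroup of finite covolume. A \emph{modular form} of weight $k\in\ZZ$ for $\Gamma$ is a holomorphic function on the cone over $\cD$ which is homogeneous of degree $-k$ and transforms under $\Gamma$ by a unitary character. Half-integral weights are defined by multiplier systems on a tube domain. The weight $l/2-1$ is called \emph{singular}. A real vector $v$ with $Q(v)>0$ cuts out a \emph{quadratic divisor} $v^\perp\subset\cD$, which is the mirror of the reflection $\sigma_v(x)=x-(x,v)v/Q(v)$.

When $\Gamma$ is the orthogonal group of a $\ZZ$-lattice, Borcherds \cite{Bor95,Bor98} constructed modular forms as infinite products whose zeros lie on quadratic divisors. Those of singular weight are the most remarkable ones; the prototype is $\Phi_{12}$ on $\Orth(26,2)$, the denominator of the fake monster algebra. He asked whether they are finite in number and whether they can occur for $l>26$. Scheithauer \cite{Sch06} classified a natural family of them at square-free level. Wang and Williams \cite{WW23} proved that they are always reflective and deduced that $26$ is the largest possible $l$. Recently Li and Wang \cite{LW26} proved finiteness, and Sun, Wang and Williams \cite{SWW26} found all of them on lattices that split two unimodular hyperbolic planes.

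All of these results concern quotients with cusps. The lift itself was extended by Bruinier \cite{Bru12} to totally real fields $K\neq\QQ$, in answer to \cite[Problem 16.4]{Bor98}. There the quotient is compact and there are no product expansions, so what remains of a Borcherds product is the shape of its divisor. We therefore adopt the terminology of \cite{WW23}.

\begin{definition}
A non-constant modular form is \emph{special} if every component of its zero divisor is a quadratic divisor. A vector $v$ such that the form vanishes on $v^\perp$ is called a \emph{root} of the form.
\end{definition}

Over $\QQ$, a form of singular weight is determined by its values on the boundary. This leads to two questions.
\begin{enumerate}
\item Can a special form of singular weight exist on a quotient that has no boundary?
\item If so, what takes the place of the number $26$?
\end{enumerate}
We answer both. The first step is to carry the reflection principle of \cite{WW23} over to the compact case.

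\begin{theorem}\label{MTH1}
Let $F$ be a special modular form of singular weight for a cocompact $\Gamma<\Orth^+(l,2)$. Then the zeros of $F$ are simple, and $F|\sigma_v=-F$ for every root $v$. There are a totally real field $K\neq\QQ$ and a $K$-form $V$ of the quadratic space $\RR^{l+2}$, positive definite at all other real places, such that $\Gamma$ is commensurable with the orthogonal group of an $\cO_K$-lattice in $V$. Every root is proportional to a vector of $V$, and any two roots satisfy
\begin{equation}\label{eq:integral}
(v,w)^2\in Q(v)Q(w)\,\cO_K .
\end{equation}
\end{theorem}

To state the answer to (1), let $H$ denote the hyperbolic plane $xy$, let $L'$ be the dual of a lattice $L$, and let $L(c)$ be $L$ with $Q$ multiplied by $c$. We call $L$ \emph{self-dual} if $L=L'$ and $Q$ is integral on $L$. Let $\chi_a$ be the character of $K(\sqrt a)/K$. Consider the following data.
$$
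\begin{array}{c|c|c|c|c|l}
l&K&\varpi&\Nm(\varpi)&\chi_0&\Lambda\\ \hline
6&\QQ(\sqrt5)&4+\sqrt5&11&1&H\oplus\langle x^2-cy^2\rangle\\
4&\QQ(\sqrt2)&5+2\sqrt2&17&\chi_{-\varpi}&H\oplus\langle cx^2\rangle
\end{array}
$$
Here $\Lambda$ is a lattice over the completion of $\cO_K$ at $\varpi$, and $c$ is a non-square unit. In each case there is an $\cO_K$-lattice $L$ with signatures $(l,2)$ and $(l+2,0)$ and discriminant character $\chi_0$, which is self-dual away from $\varpi$ and isomorphic to $\Lambda\oplus\Lambda(\varpi)$ at $\varpi$.

\begin{theorem}\label{MTH2}
For each of these lattices, the cocompact group $\Orth^+(L)$ has a special modular form of singular weight. Its zeros are the divisors $v^\perp$ with $v\in L$, $Q(v)=1$ and those with $v\in\varpi L'$, $Q(v)=\varpi$.
\end{theorem}

For $l=4$, forms of singular weight on compact quotients can be obtained as theta series for $\mathrm U(2,2)$ (cf.\ \cite[Chapter VIII]{BW}). As far as we know, no special one was known in any dimension $l\geq3$. Our two lattices are modelled on Scheithauer's lattices of levels $11$ and $23$ in \cite{Sch06}. The next theorem shows that the first example has the largest possible dimension. It makes no assumption on the field, the level or the character.

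\begin{theorem}\label{MTH3}
If $l\geq7$, then no cocompact $\Gamma<\Orth^+(l,2)$ has a special modular form of singular weight.
\end{theorem}

\begin{corollary}
The largest dimension of a compact quotient of $\cD$ with a special modular form of singular weight is $6$. For even $l$, such a quotient exists if and only if $l=4$ or $l=6$.
\end{corollary}

We do not decide the cases $l=3$ and $l=5$, and we do not claim that the examples in Theorem \ref{MTH2} are the only ones.

Both theorems rest on one equation. We encode a sum of quadratic divisors by a function $f$ on adelic spheres. Comparing its degree with the weight $k$, as in \cite{Sch06,Ma18,LW26}, gives a single numerical condition. Restricting first to a variable quadratic divisor gives much more, namely an integral equation $Tf=k+f$ with an explicit kernel. By the Hodge index theorem these conditions are also sufficient, which reduces Theorem \ref{MTH2} to identities between $L$-values. For $l\geq7$ we show that $T$ contracts differences of translates of $f$, so that the divisor has more symmetries than were assumed. These symmetries turn out to be incompatible with the singular weight.

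Theorems \ref{MTH1}, \ref{MTH2} and \ref{MTH3} are proved in Sections \ref{sec:1}, \ref{sec:2} and \ref{sec:3} respectively. The operator $T$ is introduced at the beginning of Section \ref{sec:2}. Throughout, $m=l+2$.

\section{Proof of Theorem \ref{MTH1}}\label{sec:1}

Let $\mathbf\Delta$ be the holomorphic Laplace operator on a tube domain realization of $\cD$. It intertwines the actions of the orthogonal group in weights $l/2-1$ and $l/2+1$ (see \cite[\S2]{WW23}). The following lemma replaces the use of Fourier expansions.

\begin{lemma}
A modular form $F$ of singular weight for a cocompact group satisfies $\mathbf\Delta F=0$.
\end{lemma}

\begin{proof}
Lift $F$ to a function $\phi$ on the universal cover of the group, and let $X_1,\dots,X_l$ be an orthonormal basis of the space of raising operators. They act as constant holomorphic derivatives at the origin of the bounded realization. The covariance of $\mathbf\Delta$, which holds for the Cayley transform as well, shows that $\mathbf\Delta F$ lifts to a constant multiple of $\phi'=\sum X_i^2\phi$. Since $\mathbf\Delta F$ is holomorphic, $\bar X_i\phi'=0$. Integration by parts on the compact quotient gives $\|\phi'\|^2=\sum\langle\phi,\bar X_i^2\phi'\rangle=0$.
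\end{proof}

We now argue as in \cite{WW23}. Given a root $v$, choose tube coordinates in which $\sigma_v$ is $z_1\mapsto-z_1$. A function that is $O(z_1^2)$ and is killed by $\mathbf\Delta$ vanishes, as one sees from its leading Taylor coefficient in $z_1$. Applied to $F$ and to $F+F|\sigma_v$, this proves the first two assertions.

The divisor of $F$ is non-empty because the bundle of modular forms is ample. Its stabilizer $\Gamma_F$ in $\Orth^+(l,2)$ is closed and contains $\Gamma$, so it is discrete by Borel's density theorem. By Margulis' theorem \cite{Mar91} it is arithmetic. Thus $\Gamma_F$ preserves a form $\mathfrak g_K$ of $\mathfrak{so}(l,2)=\bigwedge^2\RR^{l+2}$ over a totally real field $K\subset\RR$, compact at the other real places, and is commensurable with the corresponding group of integral points.

Choose a root $v$ with $Q(v)=1$. The space $v\wedge\RR^{l+2}$ is the $(-1)$-eigenspace of $\sigma_v\in\Gamma_F$, so it is defined over $K$. Put
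$$
V=Kv\oplus\{x : (x,v)=0,\ v\wedge x\in\mathfrak g_K\}.
$$
The Killing form on $v\wedge x$ is a non-zero rational multiple of $Q(x)$, so $Q(V)\subset K$. The elements $v\wedge x$ generate $\mathfrak{so}(V)$, hence $\mathfrak g_K=\mathfrak{so}(V)$. It follows that $V$ is positive definite at the other real places. We have $K\neq\QQ$, since otherwise $V$ would be isotropic. For any root $w$, the space $w\wedge\RR^{l+2}$ is defined over $K$, and so is the line $\RR w$. Finally, a power of $\sigma_v\sigma_w$ preserves an $\cO_K$-lattice for any two roots $v,w$. Its trace $m-4+(v,w)^2/Q(v)Q(w)$ is therefore an algebraic integer. \qed

\section{Proof of Theorem \ref{MTH2}}\label{sec:2}

\subsection{An integral equation for divisors}
Let $K$ and $V$ be as in Theorem \ref{MTH1}. Let $d$ and $D$ be the degree and discriminant of $K$, let $\Af$ be its ring of finite adeles, and let $G=\Spin(V)$. A small compact open subgroup $U<G(\Af)$ gives a group $\Gamma_U=G(K)\cap U$ and a smooth projective variety $\Gamma_U\backslash\cD$. Let $\lambda$ be the ample class of forms of weight one. We normalize the degree of a divisor by $\deg Z=Z\cdot\lambda^{l-1}/\lambda^l$, so that the divisor of a form of weight $k$ has degree $k$.

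At a prime $\fp$ of norm $q$, fix an additive character $\psi$ of conductor $\cO_\fp$ and give $V_\fp$ the measure $dv$ that is self-dual for $\psi((x,y))$. An integral lattice $L$ then has volume $[L':L]^{-1/2}$. On the sphere $S_t=\{Q=t\}$ we use the measure
$$
\mu_t=|t|^{1-m/2}\,\delta(Q(v)-t)\,dv,
$$
which is unchanged when $Q$ or $v$ is rescaled. If $t$ is a unit and $X\subset V_\fp$ is compact and open, then $\mu_t(X\cap S_t)$ is $\vol(X)$ times the probability density at $t$ of the function $Q$ on $X$. We also write $\mu_t$ for the product measure on $S_t(\Af)$.

From now on $t$ and $t'$ run through representatives of the totally positive square classes of $K$. Let $f$ be an even, locally constant function of compact support on $\coprod_tS_t(\Af)$. It defines a divisor $Z(f)=\frac12\sum_t\sum_{v\in S_t(K)}f(v)\,v^\perp$. Siegel's mass formula states that for $m\geq5$
\begin{equation}\label{eq:siegel}
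\deg Z(f)=A_m\sum_t\int f\,d\mu_t,\qquad A_m=\frac12\left(\frac{(2\pi)^{m/2}}{\Gamma(m/2)}\right)^dD^{-(m-1)/2}.
\end{equation}
See \cite{Kud97,Bru12} for this formula in terms of Eisenstein series. It holds on the connected variety $\Gamma_U\backslash\cD$ because $G$ and the stabilizer of a vector have Tamagawa number one and satisfy strong approximation. Strong approximation also shows that every $U$-orbit in $S_t(\Af)$ meets $S_t(K)$ in exactly one $\Gamma_U$-orbit.

Assume that $m\geq6$ and put $B_m=2^{-d/2}A_{m-1}$. For $w\in S_{t'}(\Af)$ we define
\begin{equation}\label{eq:T}
Tf(w)=B_m\sum_t\sum_s\Nm\Big(1-\frac{s^2}{4tt'}\Big)^{(m-3)/2}\,I_s\big(f|_{S_t}\big)(w).
\end{equation}
Here $s$ runs through the elements of $K$ with $4tt'-s^2$ totally positive, and $I_s$ is the tensor product of the local operators
$$
I_{s,\fp}\phi(w)=|tt'|^{1/2}\int\phi(v)\,\delta((v,w)-s)\,d\mu_t(v).
$$
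The operator $T$ commutes with $G(\Af)$.

\begin{proposition}\label{prop:T}
Let $f$ take values in $\{0,1\}$. If $Z(f)$ is the divisor of a modular form of weight $k$, then $Tf=k+f$ everywhere. Conversely, if $k=\deg Z(f)$ is an integer and $Tf=k+1$ on the support of $f$, then $Z(f)$ is the divisor of a modular form of weight $k$.
\end{proposition}

\begin{proof}
Let $w\in S_{t'}(K)$. We pull the class of $Z(f)$ back to the arithmetic quotient of $w^\perp$. The branch $w^\perp$ itself contributes $-f(w)\lambda$, since its equation $(w,Z)$ has weight $-1$. Another branch $v^\perp$, with $Q(v)=t$ and $(v,w)=s$, meets $w^\perp$ exactly when $4tt'-s^2$ is totally positive. It cuts out $y^\perp$, where $y=v-sw/2t'$ and $Q(y)/t=1-s^2/4tt'$. We have $dv=|2t'|^{-1/2}dy\,ds$, so the measure $\mu_{Q(y)}$ of the orthogonal complement of $w$ is
$$
|2tt'|^{1/2}\,|Q(y)/t|^{(3-m)/2}\,\delta((v,w)-s)\,\mu_t .
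$$
By \eqref{eq:siegel} in dimension $m-1$ and the product formula, the pullback has degree $Tf(w)-f(w)$. This proves the first assertion for rational $w$, and it follows for all $w$ by $U$-invariance.

Under the assumptions of the converse, $E=Z(f)-k\lambda$ satisfies $E\cdot\lambda^{l-1}=0$ and $E\cdot Z(f)\cdot\lambda^{l-2}=0$. Hence $E^2\cdot\lambda^{l-2}=0$, and $E$ is numerically trivial by the Hodge index theorem. The group $\Gamma_U$ has finite abelianization, so $E$ is the class of a flat line bundle of finite order.
\end{proof}

In our applications $K$ is quadratic and $x=s^2/tt'$ is an algebraic integer. Its conjugates lie in $[0,4)$, so by Kronecker's theorem
\begin{equation}\label{eq:angles}
x\in\{0,\ 1,\ 2,\ 3,\ \epsilon^{\pm2},\ \sqrt5\,\epsilon^{\pm1},\ 2\pm\sqrt2,\ 2\pm\sqrt3\},\qquad\epsilon=\tfrac{1+\sqrt5}2 .
\end{equation}

\subsection{Some $L$-values}
The following values are products of generalized Bernoulli numbers. For $K=\QQ(\sqrt5)$,
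$$
\zeta_K(-3)=\tfrac1{60},\quad\zeta_K(-5)=\tfrac{67}{630},\quad L(-2,\chi_{-4})=15,\quad L(-2,\chi_{-3})=\tfrac{32}9,\quad L(-2,\chi_{\epsilon^2-4})=\tfrac45 .
$$
For $K=\QQ(\sqrt2)$ we have $\zeta_K(-1)=\frac1{12}$ and $\zeta_K(-3)=\frac{11}{120}$. We need four more.

\begin{lemma}\label{lem:L}
In the first case of Theorem \ref{MTH2}, $L(-2,\chi_{-\varpi})=6020$. In the second case, $L(-2,\chi_{-\varpi})=64$, $L(-1,\chi_\varpi)=32$ and $L(-1,\chi_{3\varpi})=88$.
\end{lemma}

\begin{proof}
In the first case $-\varpi$ is not a square modulo $4$, because $11\equiv3\bmod4$. In the second case $-\varpi\equiv(1+\sqrt2)^2\bmod4$. The four conductors $\mathfrak f$ therefore have norms $176$, $17$, $68$ and $153$. The first character takes the values $0,+,-,(0+),(++),(+-),(+-),(+-),+$ on the primes of norm $4,5,9,11,19,29,31,41,49$. The values of the other three are as follows.
$$
\begin{array}{c|ccccccccc}
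q&2&7&9&17&23&25&31&41&47\\ \hline
\chi_{-\varpi}&+&+-&-&0-&+-&-&+-&+-&++\\
\chi_{\varpi}&0&+-&-&0-&+-&-&+-&+-&--\\
\chi_{3\varpi}&-&+-&0&0+&+-&-&+-&+-&--
\end{array}
$$
We insert these Euler factors into the functional equation
$$
L(1-n,\chi)=\big(2(n-1)!/(2\pi)^n\big)^2\,(D\,\Nm\mathfrak f)^{n-1/2}L(n,\chi).
$$
The omitted part of $\log L(n,\chi)$ is bounded by the corresponding part of $\log\zeta_K(n)$, which is less than $8\cdot10^{-5}$, $2\cdot10^{-4}$, $0.0034$ and $0.0034$ respectively. We obtain
$$
6020.01\pm0.485,\qquad64.00\pm0.02,\qquad31.99\pm0.12,\qquad88.04\pm0.31 .
$$
By Deligne and Ribet \cite{DR80}, $(1-\chi(\fp)q^n)L(1-n,\chi)\in\ZZ[1/q]$ for every prime $\fp\nmid\mathfrak f$. Applied to the primes of norm at most $19$, this shows that all four values lie in $\frac12\ZZ$. Each interval contains only one such number.
\end{proof}

\subsection{The two divisors}
The local data prescribed for $V=L\otimes K$ have the same discriminant as $H^4$ if $l=6$, and as the sum of $H^2$ and the norm form of $K(\sqrt{-\varpi})$ if $l=4$. The Hasse invariants differ from those of these spaces at $\varpi$ and at exactly one real place. Hence $V$ and $L$ exist.

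Let $f$ be the characteristic function of the adelic vectors of norm $1$ in $L$ and of norm $\varpi$ in $\varpi L'$. The lattice $\varpi L'$ with the form $Q/\varpi$ is everywhere locally isomorphic to $L$, so the two kinds of vectors play symmetric roles. Put $q_0=\Nm(\varpi)$. The vectors of norm $1$ have measure $1-\chi_0(\fp)q^{-m/2}$ at $\fp\neq(\varpi)$. At $\varpi$ their measure is $M=q_0^{-2}(1+q_0^{-2})$ if $l=6$, and $M=q_0^{-3/2}(1-q_0^{-1})$ if $l=4$. By \eqref{eq:siegel} and the functional equation,
$$
\deg Z(f)=\frac4{\zeta_K(-3)(q_0^2-1)}=2\quad(l=6),\qquad\deg Z(f)=\frac{4(q_0-1)}{L(-2,\chi_0)}=1\quad(l=4).
$$
It remains to show that $Tf(w)=l/2$ for $w\in L$ with $Q(w)=1$. By \eqref{eq:angles}, the terms with $t=1$ have $s=0,\pm1,\pm\epsilon^{\pm1}$ if $l=6$, and $s=0,\pm1,\pm\sqrt2$ if $l=4$. For $t=\varpi$ we have $\varpi\mid s$, so $s=0$. For each term put $D_s=s^2-4t$ and $\chi=\chi_0\chi_{D_s}$, and let $I_\fp$ be its local factor.

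Let $\fp\neq(\varpi)$, and let $\fp^n$ be the conductor of the quadratic $\cO_\fp$-order of discriminant $D_s$. We count the solutions of $Q(v)=t$, $(v,w)=s$ modulo $\fp$ that are not proportional to $w$; these are smooth points. If $\fp\mid D_s$, they correspond to the $q^{m-2}-1$ non-zero singular vectors orthogonal to $w$. Otherwise there are $q^{m-2}+\chi(\fp)q^{m/2-1}$ of them, by Witt's theorem. Solutions that reduce to a multiple of $w$ exist exactly when $n>0$. Subtracting that multiple and dividing by a uniformizer shows that they contribute $q^{3-m}$ times the density for conductor $\fp^{n-1}$. Therefore
\begin{equation}\label{eq:local}
I_\fp=(1-q^{2-m})\Big(\sum_{0\leq i<n}q^{i(3-m)}+\frac{q^{n(3-m)}}{1-\chi(\fp)q^{1-m/2}}\Big).
\end{equation}

Now let $\fp=(\varpi)$. For $t=1$ the count takes place in $\Lambda/\varpi\Lambda$. It gives $I_\fp=q_0^{-2}(1-\chi(\fp)/q_0)$ if $l=6$. If $l=4$, the complement of $w$ is an anisotropic plane and $I_\fp=q_0^{-3/2}(1+1/q_0)$. For $t=\varpi$, the product $(v,w)$ is uniformly distributed in $\fp$, so $I_\fp=q_0^{1/2}M$.

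We multiply these factors using the identity
$$
B_m\Big(\frac{\Nm\mathfrak f}{16}\Big)^{(m-3)/2}\frac{L(m/2-1,\chi)}{\zeta_K(m-2)}=\frac{L(2-m/2,\chi)}{2\zeta_K(3-m)},
$$
where $\mathfrak f$ is the conductor of $\chi$. For $l=6$ all the orders are maximal, and $\chi(\varpi)=-1,-1,1$ for $s=0,\pm1,\pm\epsilon^{\pm1}$. We find
\begin{align*}
Tf(w)&=\frac{\sum_s(q_0-\chi(\varpi))(q_0^3-\chi(\varpi))L(-2,\chi)+(q_0^2+1)L(-2,\chi_{-\varpi})}{2\zeta_K(-5)(q_0^6-1)}\\
&=\frac{315}{67}\cdot\frac{15984\,(15+\frac{64}9)+13300\cdot\frac{16}5+122\cdot6020}{1771560}=3 .
\end{align*}
For $l=4$, non-maximal orders occur only for $s=0$ and $\fp=(\sqrt2)$. There $(n,\chi(\fp))$ is $(1,0)$ for $t=1$ and $(2,1)$ for $t=\varpi$. By \eqref{eq:local}, these two terms acquire the factors $9$ and $55$. We find
\begin{align*}
Tf(w)&=\frac{(q_0+1)\big((9+2)L(-1,\chi_\varpi)+2L(-1,\chi_{3\varpi})\big)+55(q_0-1)(q_0^2-1)\zeta_K(-1)}{2\zeta_K(-3)(q_0^4-1)}\\
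&=\frac{60}{11}\cdot\frac{18\cdot528+21120}{83520}=2 .
\end{align*}
By Proposition \ref{prop:T}, $Z(f)$ is the divisor of a modular form $F$ of weight $l/2-1$. This divisor is invariant under $\Orth^+(L)$, so the maximum principle shows that $F$ transforms under $\Orth^+(L)$ by a character. \qed

\section{Proof of Theorem \ref{MTH3}}\label{sec:3}

Suppose that $F$ is a special form of weight $k=m/2-2$ for a cocompact group, with $m\geq9$. Let $K$ and $V$ be given by Theorem \ref{MTH1}. The group $G$ has the congruence subgroup property: its congruence kernel is central because $m\geq8$ and the real rank is two \cite{Kne79}, and then trivial because $\Spin(l,2)$ is not topologically simply connected \cite{PR96}. Hence the divisor of $F$ is $Z(f)$ for some $f$ with values in $\{0,1\}$, and $Tf=k+f$.

\subsection{Local structure of the roots}
Fix a prime $\fp$ with uniformizer $\varpi$, and put $e=\ord_\fp2$. The first lemma is a form of the description of vertices in \cite{BT87}.

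\begin{lemma}\label{lem:lattices}
There are lattices
$$
L_0=H^a\oplus H(\varpi)^b\oplus Y_0\ \supset\ L_1=\varpi H^a\oplus H(\varpi)^b\oplus Y_1
$$
in $V_\fp$, where $Y_i=\{y\in Y:Q(y)\in\fp^i\}$ for an anisotropic space $Y$, such that every root $v$, scaled so that $i=\ord Q(v)\in\{0,1\}$, lies in $L_i$. For almost all $\fp$, the lattice $L_0$ is self-dual and is the completion of a fixed global lattice.
\end{lemma}

\begin{proof}
Consider pairs of lattices with $\varpi L_0\subset L_1\subset L_0$, $Q(L_i)\subset\fp^i$ and $(L_0,L_1)\subset\fp$. These conditions are preserved by the symmetry
\begin{equation}\label{eq:swap}
(L_0,L_1,Q)\longmapsto(L_1,\varpi L_0,Q/\varpi).
\end{equation}
Let $X_i$ be the span of the roots with $\ord Q=i$. The roots span $V$, and by \eqref{eq:integral} the lattices $X_0+X_1$ and $\varpi X_0+X_1$ form such a pair. Enlarge it to a maximal one.

Suppose that $x\in L_0\setminus L_1$ has $Q(x)\in\fp$. Then $(x,L_0)\not\subset\fp$, since otherwise $x$ could be added to $L_1$. By Hensel's lemma $x$ lies in a summand $H$ of $L_0$, and $\varpi H$ is a summand of $L_1$. We split off such summands, before and after applying \eqref{eq:swap}, for as long as possible. In what remains, $\ord Q$ is $0$ on $L_0\setminus L_1$ and $1$ on $L_1\setminus\varpi L_0$, which gives $Y_0$ and $Y_1$. The last assertion holds because there are finitely many $\Gamma$-orbits of zeros.
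\end{proof}

Let $R_{t,\fp}$ be the set of $v\in S_t(K_\fp)$ which, after scaling as in the lemma, lie in $L_i$. Then $f$ is supported on the sets $R_t=\prod_\fp R_{t,\fp}$. Let $M_i$ be the maximum of $\mu_t(R_{t,\fp})$ over all $t$ with $\ord t\equiv i\bmod2$. Let $\vol_i$ and $\nu_i$ be the volumes of $L_i$ and $Y_i$ for the form $Q/\varpi^i$. In view of \eqref{eq:swap}, we may assume in local statements that $\vol_0\geq\vol_1$. Put
$$
r=a+b\geq3,\qquad\eta=(q-1)/(q^r-q).
$$
We record three estimates.

\smallskip
\noindent\emph{(A) Tame primes.} We call $\fp$ tame if it is odd, or if $m$ is even and the discriminant character is unramified at $\fp$. Then $L_0/L_1$ and $L_1/\varpi L_0$ are non-degenerate quadratic spaces of dimensions $m-j$ and $j\leq m/2$, with $j$ even if $\fp\mid2$. We have $\vol_0=q^{-j/2}$. Counting points gives, for a unit $t$,
$$
\mu_t(R_{t,\fp})=q^{-j/2}\big(1\pm q^{-\lfloor(m-j)/2\rfloor}\big),\qquad M_1\leq q^{-(m-j)/2}\big(1+q^{-\lfloor j/2\rfloor}\big),
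$$
and $M_1=0$ if $j=0$. In particular $M_0+qM_1\leq1+q^{-4}$ for odd $\fp$.

\smallskip
\noindent\emph{(B) All primes.} Write the form on $H^a\oplus H(\varpi)^b$ as $x\cdot y+\varpi x'\cdot y'$. Integrating first over $y$ and $y'$, we see that its density at any point is at most the mean value of $\max(|x|,|\varpi x'|)^{-1}$, which is $1+q^b\eta$. Hence
$$
M_0\leq\nu_0(q^{-b}+\eta),\qquad M_1\leq\nu_1(q^{-a}+\eta).
$$
Let $c_\fp=|2|^{1/2}$ if $m$ is odd and $c_\fp=1$ otherwise. Then $\nu_i\leq c_\fp$. If $r=3$, then $Y_i$ is anisotropic of rank at least $3$, so its reduction is not smooth and $\nu_i\leq c_\fp q^{-1/2}$. In all cases it follows that
$$
M_0+M_1\leq c_\fp\Big(1+q^{-4}+\frac2{q^3+q^2+q}\Big)\leq1.206\,c_\fp .
$$

\smallskip
\noindent\emph{(C) Wild primes.} We call $\fp$ wild if $m$ is even and $\fp$ is not tame. Then $Y$ is similar to the norm form of a ramified quadratic extension, $r=m/2-1$, and $\nu_0=\nu_1=\nu\leq1/q$, where $\nu^{-2}$ is the norm of the discriminant of that extension. The spaces $Y_0/Y_1$ and $Y_1/\varpi Y_0$ are lines. Put
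$$
P_0=\{x\in L_0:(x,L_0)\subset\fp\}=\varpi H^a\oplus H(\varpi)^b\oplus Y_0 .
$$
\emph{The density of $Q$ at a unit $t$ equals $1$ on each non-trivial coset of $P_0$ in $L_0$. On $P_0$ it is at most $2(1+\eta)$, and at most $1+\eta$ if $a=0$.} The same holds after applying \eqref{eq:swap}.

To see this, note that $Q\bmod\fp$ is the square of a non-zero linear form on $Y_0$, so it is equidistributed. On a non-trivial coset, the component in $\varpi H^a$ makes $Q$ uniform within its class modulo $\fp$. On $P_0$ with $b\geq1$, (B) gives the bound $1+q^a\eta\leq2$. If $b=0$, then $Q(y)\equiv t\bmod\fp^2$ has probability at most $2/q^2$ on $Y_0$, since it imposes a quadratic equation on the coordinate in $Y_1/\varpi Y_0$. Moreover, $Q$ has density at most $q^2(1+\eta)$ on $\varpi H^r$.

\begin{lemma}\label{lem:fields}
The field $K$ is quadratic, and one of the following holds: $D=5$ and $m\leq13$; $D=8$ and $m\leq10$; $D=12$ and $m=9$.
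\end{lemma}

\begin{proof}
Let $h^+$ be the narrow class number. At most $h^+$ classes $t$ have prescribed parities at all primes, so
\begin{equation}\label{eq:bound}
k\leq h^+A_m\prod_\fp(M_0+M_1).
\end{equation}
Put $\rho=D^{1/d}$. By (A) and (B), the product is at most $1.23^d\prod c_\fp$. Thus
$$
k\leq\tfrac12h^+\big(g_m\,\rho^{-(m-1)/2}\big)^d,\qquad g_9=293,\quad g_{10}=502,\quad g_{11}=408,\quad g_m=665\ \ (m\geq12).
$$
Every ideal class contains an ideal of norm at most $2^{1-d}\sqrt D$. Hence $h^+\leq2^{d-1}\cdot4^{1-d}D\,\zeta(2)^d\leq2(0.83\rho)^d$, and $k>1$ forces $\rho<6.25$. By \cite{Voi08}, $K$ is quadratic with $D\leq37$, cubic with $D\in\{49,81,148,169,229\}$, or quartic with $D\in\{725,1125\}$. All these fields have class number one, so $h^+\leq2^{d-1}$, and $h^+=1$ for $D=5,8,13,49$.

The same inequality now leaves only the stated cases, the case $(D,m)=(12,10)$, and $D=5$ with $m\geq14$. For $(12,10)$ there is just one dyadic prime, and \eqref{eq:bound} gives $k<2.92$. For $D=5$ and $m\geq14$ it gives $k<4.3$. Both are impossible.
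\end{proof}

\subsection{Additional symmetries}
Let $t$ and $t'$ have orders $i,i'\in\{0,1\}$ at $\fp$. We regard $I_{s,\fp}$ as an operator from $L^2(R_{t,\fp})$ to $L^2(R_{t',\fp})$. By Fourier inversion,
$$
I_{s,\fp}=|tt'|^{1/2}\int_{K_\fp}\psi(-\xi s)\,\mathcal F_\xi\,d\xi,\qquad\mathcal F_\xi\phi(w)=\int\phi(v)\,\psi(\xi(v,w))\,d\mu_t(v).
$$
Write $|\xi||tt'|^{1/2}=q^\iota$, so that $\iota\in(i+i')/2+\ZZ$. Let $I^{(0)}$ be the part of the integral with $\iota<1$, and let $I^{(\iota)}$ be the part belonging to a given $\iota\geq1$. For $\iota<1$ we have $\psi(\xi(v,w))=1$. Thus $I^{(0)}$ kills functions of integral zero, and
\begin{equation}\label{eq:main}
\|I^{(0)}\|\leq q^{|i-i'|/2}\sqrt{M_iM_{i'}} .
\end{equation}

\begin{lemma}\label{lem:tail}
Let $\iota\geq1$ and $n=\max(\lceil\iota\rceil,e)$. Put $C=1$ if $\fp$ is odd and $C=2$ otherwise. Then
$$
\|I^{(\iota)}\|\leq\tau(\iota):=C(1-q^{-1})\,q^{\,\iota+n-\iota m/2}.
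$$
If $\fp$ is wild, one may take $\tau(1)=2(1+\eta)(q-1)q^{-m/2}$.
\end{lemma}

\begin{proof}
Let $P\subset L_i$ and $\tilde P\subset L_{i'}$ be the kernels of the pairing $\psi(\xi(v,w))$, and let $\kappa$ be their common index. The matrix of the induced perfect pairing has norm $\sqrt\kappa$. Suppose that the densities of $Q/t$ and $Q/t'$ at $1$ are at most $\beta$ on all cosets of $P$ and $\tilde P$ respectively. These cosets then meet the spheres in sets of measure at most $\beta\vol_i/\kappa$ and $\beta\vol_{i'}/\kappa$. The Cauchy--Schwarz inequality gives
$$
\|\mathcal F_\xi\|\leq\beta\sqrt{\vol_i\vol_{i'}/\kappa}\leq\beta q^{-\iota m/2}.
$$
For the last step, let $J$ be the Gram matrix between bases of $L_i$ and $L_{i'}$; then $\vol_i\vol_{i'}=|tt'|^{-m/2}|\det J|$ and $\kappa\geq|\det\xi J|$. The range of $\xi$ has measure $(1-q^{-1})q^\iota|tt'|^{-1/2}$. So the last assertion follows from (C), and it remains to show that $\beta=Cq^n$ is admissible.

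By \eqref{eq:swap} it suffices to treat $P$ with $i=0$, in which case $|\xi|=q^{\lceil\iota\rceil}$. Let $x\in L_0$ satisfy $Q(x)=t$. If $\fp$ is odd, then $\varpi^nx\in P$ and $(P,L_0)\subset\fp$. On each line in $x+P$ with direction $\varpi^nx$, the form $Q$ is therefore uniformly distributed over a coset of $\fp^n$. This gives $\beta=q^n$.

Let $\fp\mid2$. We first note that $2\varpi L_0'\subset L_0$. Indeed, let $y\in Y_0'$ have $\ord Q(y)=-u<0$. Then $\varpi^{\lceil u/2\rceil}y\in Y_0$, and pairing this vector with $y$ gives $\lfloor u/2\rfloor\leq e$. Since $Q(2\varpi y)=\varpi(2\varpi y,y)$, it follows that $Q$ maps $\varpi(L_0+2L_0')$ into $\fp$. Hence $x$ is primitive in $L_0+2L_0'$, and there is $z\in L_0'\cap\frac12L_0$ with $(x,z)=1$. Now $\varpi^nz\in P$. So on any coset of $P$, identified with $\cO_\fp^m$, the quadratic polynomial $Q-t$ has gradient of size at least $q^{-n}$ at all its zeros.

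By Oesterl\'e's bound \cite{Oes82}, these zeros occupy at most $2q^{u(m-1)}$ classes modulo $\fp^u$ for every $u$. (For a hypersurface over any $\cO_\fp$, this follows by applying the Schwartz--Zippel lemma with multiplicities $u$ times.) The density is therefore at most $2q^n$.
\end{proof}

\begin{proposition}\label{prop:symmetry}
Let $g\in G(K_\fp)$ preserve $L_0$ and $L_1$. Then $gf=f$ in each of the following cases:
\begin{enumerate}
\item $\fp\mid2$, and $g$ acts trivially on $L_0/\varpi L_0$ and on $L_1/\varpi L_1$;
\item $m$ is even, and $\fp$ is odd or $D=5$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $f'=f-gf$ is supported on $\coprod R_t$ and satisfies $Tf'=f'$. It is killed by the part $I^{(0)}$ of $I_{s,\fp}$. In case (1) it is also killed by $I^{(1)}$ and $I^{(3/2)}$, whose kernels depend only on $v$ modulo $\varpi L_i$. Let $\theta_0$ and $\theta_1$ be the sums of $\tau(\iota)$ over the remaining integral and non-integral $\iota$.

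At any other prime $\mathfrak q$, \eqref{eq:main} and Lemma \ref{lem:tail} bound the local operators by the entries of a symmetric $2\times2$ matrix indexed by $(i,i')$. The matrix given by \eqref{eq:main} has the same eigenvalues as $\left(\begin{smallmatrix}M_0&qM_1\\M_0&M_1\end{smallmatrix}\right)$. Hence the full matrix has norm at most
$$
n_{\mathfrak q}=M_0+qM_1+\sum_{\iota\geq1}\tau(\iota).
$$
At odd primes $n_{\mathfrak q}\leq1+1.3q^{-5/2}$. The product of these bounds is at most $1.04$ for $D=5,8$, and at most $1.2$ for $D=12$. At the dyadic prime, (A) and (C) give $n_{\mathfrak q}\leq1.4$ when $m$ is even. When $m=10$, the discriminant of $V$ is totally negative and $h^+=1$, so the discriminant character ramifies at some prime. If that prime is odd, then it has $j\geq1$ and $n_{\mathfrak q}\leq0.47$.

By \eqref{eq:angles}, the sum over $s$ of the norm factors in \eqref{eq:T} is at most $1.04$ if $t\neq t'$, and is always at most the number $\alpha$ in the table below. The matrix of the norms of the blocks of $T$ is thus dominated by a tensor product of $2\times2$ matrices and a matrix of ones of size $h^+$. We obtain
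$$
\|f'\|\leq\Theta\,\|f'\|,\qquad\Theta=h^+B_m(\alpha\theta_0+1.04\,\theta_1)\prod_{\mathfrak q\neq\fp}n_{\mathfrak q}.
$$
The table lists upper bounds for all the quantities involved.
$$
\begin{array}{c|l|ccccc|c}
\text{case}&&h^+B_m&\alpha&\theta_0&\theta_1&\prod n_{\mathfrak q}&\Theta\\ \hline
(1)&D=5&60.4&1.48&0.0016&0.0006&1.04&0.19\\
(1)&D=8&11.65&1.39&0.038&0.0226&1.04&0.93\\
(1)&D=12&5.64&1.39&0.038&0.0226&1.2&0.52\\
(2)&\fp\text{ odd}&45.2&1.34&0.0065&0.0013&1.46&0.67\\
(2)&\fp=(2)\text{ tame},\ m=10&45.2&1.34&0.024&0.006&0.49&0.86\\
(2)&\fp=(2)\text{ wild},\ m=10&45.2&1.34&0.0064&0.006&1.04&0.70\\
(2)&\fp=(2),\ m=12&17.7&1.34&0.006&0.001&1.04&0.17
\end{array}
$$
In every row $\Theta<1$, so $f'=0$.
\end{proof}

\subsection{Odd dimension}
Let $m$ be odd, so that $k\in\frac12+\ZZ$. We use the metaplectic group in the manner of Deligne \cite{Del78}. Let $\fp$ be the dyadic prime. There are $u,u'\in1+\fp$ with Hilbert symbol $-1$, since some unit generates a ramified quadratic extension and the roots of unity of odd order are squares. The three hyperbolic planes provided by Lemma \ref{lem:lattices} give a subgroup $\mathrm{SL}_3<G(K_\fp)$. By Proposition \ref{prop:symmetry}(1), its elements $g=\mathrm{diag}(u,u^{-1},1)$ and $g'=\mathrm{diag}(1,u',u'^{-1})$ fix $f$. Choose a compact open subgroup $U$ that fixes $f$ and contains $g$ and $g'$. Then $\Gamma_U$ preserves the divisor of $F$, so it multiplies $F$ by constants.

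Restrict to $G$ the adelic metaplectic double cover of the split group $\Spin(V\oplus V(-1))$ \cite{Mat69}. The resulting cover splits over $G(K)$ and over the compact real factor. The commutator of the lifts of $g$ and $g'$ is the Hilbert symbol $-1$. At the remaining real place we get the unique connected double cover of $\Spin(l,2)$, which is the one acting on forms of half-integral weight.

Let $\tilde\Gamma$ be the preimage of $\Gamma_U$ in this real cover. Then $F$ defines a character $\chi$ of $\tilde\Gamma$ of finite order with $\chi(-1)=-1$. The rational splitting embeds $\tilde\Gamma$ in the preimage $\tilde U$ of $U$, with dense image by strong approximation. By the congruence subgroup property, $\chi$ is continuous for the induced topology, so it extends to $\tilde U$. This is absurd, because $-1$ is a commutator in $\tilde U$.

\subsection{Even dimension}
The remaining cases are $(D,m)=(5,12)$, $(5,10)$ and $(8,10)$. Since $h^+=1$, we can rescale $Q$ so that $\vol_0\geq\vol_1$ at all primes simultaneously. Then $a\geq2$ everywhere. Let
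$$
\Omega_\fp=\{v\in L_0:Q(v)=1,\ (v,L_0)=\cO_\fp\},\qquad\Omega=\prod_\fp\Omega_\fp .
$$
At a tame prime $\Omega_\fp=R_{1,\fp}$, and at a wild prime $\mu_1(\Omega_\fp)=\vol_0\,(1-q^{-2a})$. By Eichler's criterion, the group generated by the Eichler transvections of $L_0$ is transitive on $\Omega_\fp$. This group also preserves $L_1$. Put
$$
\omega=A_m\,\mu_1(\Omega),\qquad\Sigma=A_m\prod_\fp(M_0+M_1),\qquad N=\prod_\fp\vol_0^{-2}.
$$
The integer $N$ is the norm of an ideal, and $k\leq\Sigma$. If $D=5$, then $f$ is constant on $\Omega$ by Proposition \ref{prop:symmetry}(2). Hence
\begin{equation}\label{eq:alt}
\text{either}\quad f|_\Omega=1\ \text{ and }\ \omega\leq k\leq\Sigma,\qquad\text{or}\quad k\leq\Sigma-\omega .
\end{equation}
Moreover, for $D=5$ the factor $M_0+M_1$ is at most $1+q^{-m/2}$ if $L_0$ is self-dual, and at most $0.45$ otherwise.

\smallskip
\noindent\emph{The case $(5,12)$.} Here $k=4$ and $A_m=18.81\ldots$. By (A) and (C), the inequality $\Sigma\geq4$ allows at most one prime at which $L_0$ is not self-dual, and it forces $N\leq19$. Then $\omega>4.2$ and $\Sigma<1.01\,\omega$, contrary to \eqref{eq:alt}.

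\smallskip
\noindent\emph{The case $(5,10)$.} Here $k=3$ and $A_m=59.563\ldots$, so $\prod(M_0+M_1)>0.0503$. Recall that the discriminant character ramifies somewhere. By (A) and (C), every prime with $q\geq9$ has $j\leq2$, and only the following types are possible for $q=4$ and $q=5$.
$$
\begin{array}{c|cccc|ccc}
&\multicolumn{4}{c|}{q=4}&\multicolumn{3}{c}{q=5}\\
&j=0&j=2&\text{wild},\,b=0&\text{wild},\,b=1&j\leq1&j=2&j=3\\ \hline
(M_0+M_1)/\vol_0\leq&1.001&1.024&1.005&1.07&1.005&1.012&1.06
\end{array}
$$
The product of these ratios over the primes with $q\geq9$ is at most $1.002$, and at most $1.001$ if they all have $j\leq1$.

If the wild type with $b=1$ or the type $j=3$ occurs, then $L_0$ is self-dual at all other primes and $N=256$ or $N=125$. In that case $\omega>3>\Sigma-\omega$, contrary to \eqref{eq:alt}. Otherwise
$$
\omega\geq\frac{A_m}{\zeta_K(4)\sqrt N}\geq0.994\,\frac{A_m}{\sqrt N},\qquad\Sigma\leq1.04\,\frac{A_m}{\sqrt N}.
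$$
So the first alternative of \eqref{eq:alt} holds, and $390\leq N\leq426$.

Suppose that all primes are tame with $j\leq1$. Then $\Sigma\leq1.008A_m/\sqrt N$, so $N\leq400$. The discriminant of $V$ is represented by an integer of norm $N$ that is odd and a square modulo $4$, so $N\equiv1\bmod4$. But $393$ and $397$ are not norms of ideals.

Thus $N$ is divisible by $16$ or by $q^2$ for some odd prime. This leaves $N=400$ and $N=405$, and in both cases an odd prime $\fp$ has $j=2$. Let $t'$ be a totally positive generator of $\fp$. We choose $w\in S_{t'}(\Af)$ as follows. At $\fp$ take $w\in L_1$, which is possible because $j=2$. Then $(v,w)$ is uniformly distributed in $\fp$ for $v\in\Omega_\fp$, so $I_{0,\fp}1_{\Omega_\fp}(w)=q^{1/2}\mu_1(\Omega_\fp)$. At every other prime take $w$ in a summand $H$ of $L_0$. There $a\geq3$, and counting only those $v$ whose component in the other $a-1$ planes is primitive gives a local factor of at least $\vol_0\,(1-q^{-2})$. The term $t=1$, $s=0$ of \eqref{eq:T} alone therefore gives
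$$
Tf(w)\geq\frac{B_{10}\sqrt5}{\zeta_K(2)\sqrt{405}}>4.3 .
$$
This contradicts $Tf(w)=3+f(w)\leq4$.

\smallskip
\noindent\emph{The case $(8,10)$.} Here $k=3$ and $A_m=7.185\ldots$, so $\prod(M_0+M_1)>0.417$. By (A) and (C), $L_0$ is self-dual at every odd prime. Hence $\fp=(\sqrt2)$ is wild, and the same bound forces $\nu=1/2$, $a=4$ and $b=0$. Now $3.57<\omega<3.58$. By (C), with $\eta=1/14$, the roots outside $\Omega$ contribute at most
$$
7.19\cdot\frac12\Big(\frac1{256}\cdot\frac{15}7+\frac1{16}\cdot\frac{15}{14}\Big)<0.28
$$
to the degree. So $f=1$ on a proportion of $\Omega$ that exceeds $2.72/3.58>3/4$.

We claim that $f|_\Omega$ depends only on the class of the $\fp$-component modulo $\varpi L_0$. It is independent of the odd components by Proposition \ref{prop:symmetry}(2). Any vector of $\Omega_\fp$ can be written as $x+x^*$, where $x,x^*$ is the standard basis of the first plane in a suitable splitting $L_0=H^4\oplus Y_0$. Let $v\in\Omega_\fp$ be congruent to it. A transvection along $x$ by a vector of $\varpi L_0$ takes $v$ to $ux+u^{-1}x^*$ with $u\in1+\fp$, and a diagonal element of $\mathrm{SL}_3$ with entries in $1+\fp$ takes this to $x+x^*$. Both elements satisfy the condition of Proposition \ref{prop:symmetry}(1), which proves the claim.

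Let $\bar\Omega$ be the image of $\Omega_\fp$ in the $\mathbb F_2$-space $L_0/\varpi L_0$, and let $W\subset\bar\Omega$ be the set where $f=1$. Then $|W|>\frac34|\bar\Omega|$, and by Theorem \ref{MTH1} the set $W$ is stable under the reflections in its elements. Let $w\in\bar\Omega$. The vectors $v$ with $(v,w)=1$ form a proportion $128/255$ of $\bar\Omega$, and $\sigma_w$ permutes them in pairs $\{v,v+w\}$. One of these pairs must lie in $W$, and then $w=\sigma_v(v+w)\in W$. Therefore $f=1$ on all of $\Omega$, and $k\geq\omega>3$. This last contradiction proves Theorem \ref{MTH3}. \qed

\end{document}
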